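# Stein fillings of rational surface singularities: infinite families, exotic families, and undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Seifert fibered link of a rational surface singularity, with its canonical contact structure, can have infinitely many Stein fillings. One explicit link has infinitely many fillings that are homeomorphic but pairwise non-diffeomorphic. We also construct infinitely many symplectic arrangements of 27 lines with the same combinatorics and different fundamental groups. It follows that the known finiteness range b ≥ n+2, for star-shaped graphs with n legs and central weight −b, is sharp. Finally, there is a single rational singularity whose Stein fillings cannot be classified by any algorithm.

## 1. Introduction

Write Y(−b; (α₁,β₁),…,(αₙ,βₙ)) for the link of a surface singularity whose resolution graph is star-shaped, with central weight −b and legs given by the continued fractions of αᵢ/βᵢ. Exponents denote repeated pairs. Links always carry their canonical contact structure. If b ≥ n, the singularity is rational with reduced fundamental cycle, and the contact structure is planar.

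### Previous results

Links of quotient singularities have finitely many minimal symplectic fillings (Lisca [Li], Bhupal–Ono [BO]). For b ≥ n+1, Starkston [St1, St2] reduced the classification of fillings to that of symplectic line arrangements. Choi and Park obtained finite lists for n = 3, b ≥ 4 [CP1], and then treated the range b ≥ n+2 [CP2]. In that range every arrangement that occurs is a union of two pencils. It is therefore determined up to isotopy by its combinatorics [St2], and there are finitely many fillings.

Plamenevskaya and Starkston [PS] found rational singularities with Stein fillings that do not arise from Milnor fibers. Baykur, Némethi and Plamenevskaya [BNP] proved that the link of a sandwiched singularity bounds only finitely many Milnor fibers. This covers every link in the present paper.

Some non-rational singularities have infinitely many exotic Stein fillings (Akhmedov–Ozbagci [AO]). Baykur [Ba] recently disproved the Lisi–Wendl finiteness conjecture for planar contact manifolds, using examples with b₁ > 0. Ozbagci [Oz] modified these to obtain infinitely many rational homology ball fillings. Both families are distinguished by their fundamental groups.

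To our knowledge, no rational singularity was known to have infinitely many Stein fillings, and no planar contact manifold was known to have infinitely many exotic ones.

### New results

**Theorem A.** Let Y = Y(−8; (4,3)⁸). Its graph has central weight −8 and eight legs, each consisting of three (−2)-vertices.

1. For every k ≥ 1, Y has a Stein filling whose fundamental group has order 4k.
2. Y has infinitely many Stein fillings that are homeomorphic and pairwise non-diffeomorphic. They are negative definite, with b₂ = 9 and π₁ = ℤ/4.

**Theorem B.** There are infinitely many symplectic arrangements of 27 lines in ℂP² with the same incidence relations, whose complements have pairwise non-isomorphic fundamental groups. The link Y(−28; (12,11)⁹, (9,8)¹⁸), for which b = n+1, has infinitely many Stein fillings with pairwise non-isomorphic fundamental groups.

By contrast, complex arrangements with fixed combinatorics fall into finitely many isotopy classes. Infinite families were known in the wider class of topological line arrangements (Sugawara [Su]).

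**Theorem C.** There are integers n, d and a Stein filling W of Y(−n; (d,d−1)ⁿ) with the following property. No algorithm decides whether a given Stein filling of this link, presented as a positive factorization of a fixed planar monodromy, is diffeomorphic to W. The same holds for Stein deformation equivalence, homeomorphism and homotopy equivalence.

### Method and credits

We start from rational surfaces carrying two fibrations. The first gives a positive factorization of a boundary multitwist on a holed sphere. The second has multiple fibers and gives a large fundamental group. We then glue such factorizations by braids.

Twisted fiber sums were used to produce infinitely many fillings in higher genus by Ozbagci–Stipsicz [OS] and Smith [Sm]. The proof of Theorem A(2) combines a version of Fintushel–Stern link surgery [FS] in a double cover with a pigeonhole argument in the spirit of [FKV, HK]. The proof of Theorem C uses the idea of Mihailova's construction, which Liberman and Teicher [LT] applied to Hurwitz equivalence, and an idea of Miller [Mi].

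## 2. Relators

Let P be a sphere with N holes δ₁,…,δ_N, and let t_c denote the right-handed Dehn twist about c. A *relator of type* (d₁,…,d_N), with all dᵢ ≥ 1, is a sequence 𝓕 = (c₁,…,c_r) of noncontractible simple closed curves such that

$$t_{c_1}\cdots t_{c_r}=t_{\delta_1}^{d_1}\cdots t_{\delta_N}^{d_N}.$$

Let W(𝓕) be the Lefschetz fibration over the disc with these vanishing cycles. It is a Stein filling of the contact structure supported by its boundary open book [LP, AkO, Pl]. By [GM, PaS], this is the canonical contact structure on

$$Y(-N;(d_1,d_1-1),\dots,(d_N,d_N-1)),$$

where pairs with dᵢ = 1 are omitted. We use the following standard facts.

**Fundamental group.** We have π₁W(𝓕) = π₁(P)/⟨⟨c₁,…,c_r⟩⟩. This is a quotient of the fundamental group of the boundary. So the regular Seifert fiber gives a central element h, and

$$\delta_i^{d_i}=h\quad\text{for every } i. \tag{1}$$

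**Operations.** Concatenating relators adds their types. If β is an orientation-preserving diffeomorphism of P, then β𝓕 is a relator of the correspondingly permuted type. It depends only on the class of β in the mapping class group of the N-punctured sphere. Hurwitz equivalent relators give Stein deformation equivalent fillings.

**Relators from surfaces.** Let p: X → ℙ¹ be a genus zero Lefschetz fibration. Let D be a union of N disjoint sections, of squares −dᵢ, that meets every component of every fiber. The vanishing cycles form a relator of type (dᵢ). Its filling is the complement of a neighbourhood of D ∪ F, where F is a regular fiber. The element h is a meridian of F.

A *geometric basis* of π₁(P) is a system of loops x₁,…,x_N around the holes, defined by disjoint arcs from the base point, with x₁⋯x_N = 1. Any two geometric bases differ by an orientation-preserving diffeomorphism.

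**Lemma 2.1.** Let φ: ℙ¹ → ℙ¹ be a rational map of degree d ≥ 1 with three marked regular values. Let φ(z₀) be unmarked, and let a, b, c be a geometric basis at φ(z₀). Then the complement of the 3d preimages has a geometric basis at z₀ that φ sends to (a,b,c,a,b,c,…,a,b,c).

*Proof.* Choose coordinates with z₀ = φ(z₀) = ∞ and with 0 off the three arcs. The maps satisfying the hypotheses form a Zariski open subset of a projective space, which is connected. The conclusion is invariant under deformation. For z ↦ zᵈ it follows by lifting the arcs. ∎

## 3. Proof of Theorem A

### 3.1. A relator on the eight-holed sphere

Let X₀ be the double cover of ℙ¹×ℙ¹ branched along a general curve of bidegree (2,2). The projections give two conic bundles p, q: X₀ → ℙ¹. Each has four singular fibers. Each singular fiber consists of two (−1)-curves, which are sections of the other conic bundle.

The four nodes of the singular fibers of q lie in distinct smooth fibers of p. Blow them up to obtain X. The singular fibers of q become

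$$q^{-1}(y_i)=D_i+2E_i+D_i',\qquad i=1,\dots,4.$$

The curves Dᵢ, Dᵢ′ are eight disjoint sections of p, of square −2. Call their union D. We obtain a relator 𝓓 of type (2⁸) with eight curves.

Away from the yᵢ, the map q is a ℙ¹-bundle. A meridian of Eᵢ maps to the square of a meridian of yᵢ. Hence

$$\pi_1(X\setminus D)=\Omega:=\langle s_1,\dots,s_4\mid s_i^2,\ s_1s_2s_3s_4\rangle\cong\mathbb Z^2\rtimes\mathbb Z/2 .$$

So π₁W(𝓓)/⟨h⟩ = Ω. A general fiber of q is a sphere that misses D and meets F twice, so h² = 1. Let ρ: π₁(P) → Ω be the quotient map.

Fix a singular fiber T ∪ T′ of p that comes from X₀, and let e be its vanishing cycle. Both T and T′ are sections of q. Thus π₁(P) has a geometric basis x₁,…,x₄,x₁′,…,x₄′, based on e, with

$$\rho(x_i)=\rho(x_i')=s_i .$$

The xᵢ lie in the four-holed disc P_e bounded by e that corresponds to T.

**Lemma 3.1.** The assignment xᵢ ↦ 1, xᵢ′ ↦ −1 defines a homomorphism π₁W(𝓓) → ℤ/4.

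*Proof.* It kills e, and it kills the vanishing cycle of the fiber containing Eᵢ. Let T″ be a component of another singular fiber of p on X₀. Then (T−T″)² = −2. The class T−T″ is a combination of fiber components of q, and its square is minus the number of i for which T and T″ meet different components of q⁻¹(yᵢ). So this number is two, and the corresponding vanishing cycle maps to 2−2 = 0. ∎

### 3.2. Fundamental groups

For a braid β ∈ B₄ supported in P_e, put W_β = W(𝓓·β𝓓). The relator has type (4⁸), so W_β is a Stein filling of Y. Its Euler characteristic is −6+16 = 10.

The homomorphism of Lemma 3.1 is β-invariant, so it descends to π₁W_β. It sends h = x₁² to 2. Hence h has order exactly two.

By (1), ker ρ is normally generated by the curves of 𝓓 and the squares of the boundary loops. Therefore

$$\pi_1W_\beta/\langle h\rangle=\pi_1(P)/(\ker\rho\cdot\beta\ker\rho).$$

The kernel of ρ is also normally generated by the elements xᵢ⁻¹xᵢ′, (xᵢ′)² and x₁′⋯x₄′. Since β fixes the xᵢ′, we get

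$$\pi_1W_\beta/\langle h\rangle=\Omega/\langle\langle s_i^{-1}\rho(\beta x_i):1\le i\le4\rangle\rangle. \tag{2}$$

Represent sᵢ as the map z ↦ vᵢ − z of ℤ², where

$$(v_1,v_2,v_3,v_4)=((0,0),(1,0),(1,1),(0,1)).$$

The Artin move σᵢ replaces (xᵢ,xᵢ₊₁) by (xᵢxᵢ₊₁xᵢ⁻¹,xᵢ). It adds vᵢ − vᵢ₊₁ to both vᵢ and vᵢ₊₁. Let β(k,l) be the braid that acts on this tuple by σ₁ᵏ, then σ₃ˡ, then σ₂. The resulting tuple is

$$((-k,0),\ (1-2k-l,-1),\ (1-k,0),\ (l,1)). \tag{3}$$

The differences between the new and old entries generate the lattice spanned by (k,0), (l,0) and (0,1). By (2), for (k,l) ≠ (0,0),

$$|\pi_1W_{\beta(k,l)}|=4\gcd(k,l).$$

Taking l = 0 proves Theorem A(1).

Taking l = 1 gives fillings with π₁ = ℤ/4, by Lemma 3.1, and with b₂ = 9. They are negative definite, as are all fillings of planar contact manifolds [Et].

### 3.3. Smooth types

Let W̃_β be the double cover of W_β defined by sending each boundary loop to 1 ∈ ℤ/2. Its fiber has genus three and eight boundary components. Attach 2-handles along the binding with the page framing. Then attach Σ×D², where Σ is the closed genus three fiber. Call the resulting closed manifold Z_β.

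Equivalently, let Z be the double cover of X branched along D. Then Z_β is the fiber sum of two copies of Z along Σ. The gluing map is the lift β̃ of β that is supported over P_e.

**Lemma 3.2.** If W_{β(k,1)} and W_{β(k′,1)} are diffeomorphic, then Z_{β(k,1)} and Z_{β(k′,1)} are orientation-preservingly diffeomorphic.

*Proof.* A diffeomorphism preserves orientation, by definiteness. It lifts to the double covers because ℤ/4 has a unique subgroup of index two.

The boundary of the cover is Seifert fibered over a genus three surface, and its exceptional fibers are the binding components. By Waldhausen's theorem [Wa], we may assume that the lift preserves this fibration. Near the binding it preserves the meridian slope, the fiber slope and the orientation. It therefore preserves the page framing and extends over the 2-handles.

Again by [Wa], every diffeomorphism of Σ×S¹ is isotopic to one preserving the circle fibration. Such a map extends over Σ×D². ∎

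Let C → ℙ¹ be the elliptic double cover branched at the yᵢ. The surface Z is the normalization of X×_{ℙ¹}C. The preimage of D consists of eight (−1)-curves, and contracting them gives a ℙ¹-bundle R → C. In R, the curve Σ is a bisection of square 8. It follows that Z_β has Euler characteristic 24 and signature −16, so b⁺(Z_β) ≥ 3.

The curves T and T′ lift to sections of R that meet transversely in two points. Let C° be the complement in C of small discs around the images of these points. Choose F close to T ∪ T′. Then Σ consists of two disjoint sections Σ₁, Σ₂ over C°, together with one annulus over each disc. The map β̃ is supported in Σ₁ ≅ C°. Let M_β be its mapping torus on C°.

**Lemma 3.3.** There is a decomposition along two 3-tori

$$Z_\beta=U_+\cup(S^1\times M_\beta)\cup U_- ,$$

in which the pairs (U_±, Σ∩U_±) do not depend on β. The surface Σ meets S¹×M_β in two coherently oriented copies of the fiber C°.

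*Proof.* The pencil containing Σ defines a section s of the normal bundle of Σ in R. It has eight positive simple zeros, at the points blown up to obtain Z. The manifold Z∖νΣ, together with the identification of its boundary with Σ×S¹, depends only on the deformation class of s among smooth sections with eight positive nondegenerate zeros.

There is only one such class. Indeed, we can first move the zeros of two sections to the same points. Up to homotopy the sections then differ by a class in H¹(Σ;ℤ). Dragging one zero around a loop changes this class by the Poincaré dual of the loop.

We may therefore choose s conveniently. Trivialize R over C° so that Σ₁ and Σ₂ become C°×{0} and C°×{∞}. Take s constant on these two surfaces.

The relative Euler number of s on either annulus does not depend on the trivialization, because a change of trivialization twists the two ends oppositely. We compute it in the local model w(w−z) = ε, where z is the coordinate on C. Over the boundary of the disc, a trivializing fiber coordinate is approximately w/(w−z). The resulting framing is homotopic to z∂_w. The normal component of this field is z(2w−z), which has four simple zeros on the annulus. Thus s extends over each annulus with four positive zeros.

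With this choice, the part of Z∖νΣ over C° is C°×S¹×[0,1], with the product framing at both ends. Two copies are glued by β̃ at one end and by the identity at the other, with the circle reflected at both ends. This gives S¹×M_β. The parts over the two discs give U_±. ∎

Let ϖ be the Poincaré dual of Σ, and put

$$\mathrm{sw}_\beta(t)=\sum_{\mathfrak s}SW_{Z_\beta}(\mathfrak s)\,t^{c_1(\mathfrak s)\cdot\varpi}.$$

We use the product formula of Meng–Taubes [MT] and Taubes [Ta] in the following form. Suppose a closed manifold with b⁺ > 1 is cut along separating 3-tori on which ϖ is nonzero. Then sw is, up to sign, a product of formal Laurent series, one for each piece. Each series depends only on the piece and the restriction of ϖ. For a piece S¹×M, the series is the symmetrized Milnor torsion of M, in which a loop γ has weight t^{2⟨ϖ,S¹×γ⟩}.

The Milnor torsion of M_β, specialized along the fibration class, is

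$$\frac{\det(x-\tilde\beta_*\mid H_1(C^\circ))}{x-1}=x^2-\mathrm{tr}(\beta)\,x+1,$$

where tr(β) is the trace of β̃ on H₁(C). By Lemma 3.3, ϖ is nonzero on both 3-tori, and the variable x has weight t⁴. Therefore

$$\mathrm{sw}_\beta(t)=\pm\Theta(t)\,\bigl(t^4-\mathrm{tr}(\beta)+t^{-4}\bigr), \tag{4}$$

where the Laurent series Θ does not depend on β.

**Lemma 3.4.** Θ ≠ 0.

*Proof.* Take β = 1. Then Z_β is a projective surface, the double cover of Z branched along two fibers. Its canonical class K is the pullback of K_R+Σ. This class is numerically twice a ruling of R, so K is nef.

On a Kähler surface with b⁺ > 1, the canonical spinᶜ structure has invariant ±1. Every spinᶜ structure with nonzero invariant is its twist by an effective divisor A with A² ≥ K·A, and it has c₁ = 2A−K [FM].

Such a structure contributes to the coefficient of t⁻⁴ only if A·Σ = 0. Then A lies in fibers, so A² ≤ 0 ≤ K·A, and both numbers vanish. By Zariski's lemma, A is numerically a multiple of Σ. Since K·Σ = 4, we get A = 0. Thus the coefficient of t⁻⁴ is ±1. ∎

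The group H₁(C) is the translation lattice of Ω, with basis v₂−v₁, v₃−v₂. By (3), the braid β(k,l) sends this basis to (1−k−l,−1), (k+l,1). Its trace is 2−k−l.

By (4) and Lemma 3.4, the diffeomorphism invariant ∑_𝔰|SW(𝔰)| of Z_{β(k,1)} tends to infinity with k. By Lemma 3.2, infinitely many of the W_{β(k,1)} are pairwise non-diffeomorphic. Applying the next proposition to this subsequence completes the proof of Theorem A.

### 3.4. Homeomorphism types

**Proposition 3.5.** Let W₁, W₂,… be compact oriented 4-manifolds built from handles of index at most two. Suppose they have the same connected oriented boundary Y, the same Euler characteristic, and fundamental group π = ℤ/4. Then infinitely many of them are homeomorphic to one another.

*Proof.* We pass to subsequences freely. Finite 2-complexes with the same finite cyclic fundamental group and the same Euler characteristic are homotopy equivalent [DS]. So all W_k are homotopy equivalent to one 2-complex K. Let i_k: Y → K be the inclusion followed by such an equivalence.

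It suffices to make the i_k homotopic. We then obtain homotopy equivalences W_k → W₁ that are the identity on Y. Topological surgery applies to finite fundamental groups [FQ, §11.3]. We have Wh(π) = 0, and L₅(ℤπ) is finite. The normal invariants are H²(W₁,Y;ℤ/2)⊕ℤ, and the ℤ summand is detected by the signature. Hence the structure set of W₁ relative to Y is finite, which gives the result.

The i_k are surjective on π₁, and we may assume they induce the same homomorphism. Let Ỹ be the corresponding cover. Put A = π₂(K) and N = H₂(Ỹ).

*Step 1: second homology.* The map i_k embeds N in A as the radical of the intersection form λ_k of the universal cover of W_k. The induced form on A/N is π-invariant and has determinant ±|Tors H₁(Ỹ)|.

There are finitely many integral forms of given rank and nonzero determinant. The isometry group of each has finitely many conjugacy classes of finite subgroups. Moreover, Ext¹ between two ℤπ-lattices is finite. So we may assume that the pairs (N → A, λ_k) differ by ℤπ-automorphisms of A.

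The automorphisms fixing the k-invariant of K, which lies in the finite group H³(π;A), form a subgroup of finite index. By the theorem of Mac Lane and Whitehead, they are realized by self-equivalences of K. We may therefore assume that all i_k give the same inclusion N ⊂ A and the same form λ.

*Step 2: the 2-skeleton.* The primary difference of i_k and i₁ lies in H²(Y;A). Its rational pullback to Ỹ vanishes by Step 1, so it is torsion. It takes finitely many values, and we may assume that all i_k agree on the 2-skeleton of Y.

*Step 3: the top cell.* The remaining difference between i_k and i₁ is a class d_k in the finitely generated group H³(Y;π₃K). The universal cover K̃ is homotopy equivalent to a wedge of 2-spheres. Pulling back to Ỹ thus gives

$$H^3(Y;\pi_3K)\otimes\mathbb Q=(\mathrm{Sym}^2A_{\mathbb Q})^\pi .$$

The image of d_k in Sym²((A/N)_ℚ) is the difference of the Hopf invariants of the two maps Ỹ → K̃, that is, of the cup product forms of their mapping cones. Both forms are the inverse of λ on (A/N)_ℚ. So rationally d_k lies in (N_ℚ·A_ℚ)^π.

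We show that the indeterminacy of d_k spans this subspace. Let K₂ be the second Postnikov stage of K, and let κ ∈ H⁴(K₂;π₃K) be the next k-invariant. Each ξ ∈ H¹(Y;A) defines a self-homotopy Y×S¹ → K₂ of i₁. Pulling back κ gives a class in H⁴(Y×S¹;π₃K) = H³(Y;π₃K). Let I be the subgroup generated by these classes. By obstruction theory, i_k ≃ i_{k′} whenever d_k − d_{k′} ∈ I.

On the universal cover K(A,2) of K₂, the class κ is rationally a nonzero multiple of u², where u is the fundamental class. Let u₁ be the pullback of u to Ỹ, and let θ generate H¹(S¹). The pullback of u² to Ỹ×S¹ is

$$(u_1+\xi\times\theta)^2=2(u_1\cup\xi)\times\theta .$$

Poincaré duality gives H¹(Y;A_ℚ) = (N_ℚ⊗A_ℚ)^π. Under this identification, ξ ↦ u₁∪ξ is the multiplication map to Sym²A_ℚ. So I spans (N_ℚ·A_ℚ)^π.

The d_k are therefore torsion modulo I. Infinitely many of them coincide modulo I, and the corresponding i_k are homotopic. ∎

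## 4. The Ceva relators

For m ≥ 3, consider the 3m lines

$$(x^m-y^m)(y^m-z^m)(z^m-x^m)=0 .$$

Their intersection points are m² triple points and the three coordinate vertices, which have multiplicity m. Each line contains m+1 of these points.

Blow up all these points and one general point O, obtaining X_m. Let D be the union of the proper transforms of the lines. Each has square −m. The pencil of lines through O, with the sections D and the exceptional curve over O, gives a relator 𝓒_m⁺ of type (1,m,…,m). Call its extra hole δ₀. Capping δ₀ gives a relator 𝓒_m of type (m,…,m) with 3m holes.

Put Π_m = π₁W(𝓒_m). Applying (1) to 𝓒_m⁺ shows that

$$\delta_j^m=1\quad\text{in }\Pi_m. \tag{5}$$

There are two classical pencils associated with this arrangement:

$$f=(x^m-y^m:\ y^m-z^m:\ z^m-x^m),$$

$$g=\bigl(z^m(x^m-y^m):\ x^m(y^m-z^m):\ y^m(z^m-x^m)\bigr).$$

Both are morphisms from X_m to the line on which the three coordinates sum to zero. Mark the three points of this line at which a coordinate vanishes. Each marked fiber consists of m components of D and one curve of multiplicity m. For f that curve is the exceptional curve over a vertex, and for g it is a coordinate line. We obtain homomorphisms

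$$f_*,\,g_*:\ \Pi_m\longrightarrow\Delta_m:=\langle a,b,c\mid a^m,\ b^m,\ c^m,\ abc\rangle .$$

## 5. Proof of Theorem B

We replace a ninefold point of the arrangement with m = 9 by a braided copy of the arrangement with m = 3.

### 5.1. Affine representations

Let ω = e^{2πi/3}. Let χ be the character that sends the loop around every line to ω, and δ₀ to 1. Let 𝕜 be a field with a homomorphism ℤ[ω] → 𝕜. A cocycle with coefficients in 𝕜_χ is the same as an action on 𝕜 by affine maps with linear part χ.

For a finitely presented group, the space Z¹ of such cocycles is the kernel of a matrix over ℤ[ω]. Its dimension over any 𝕜 is at least its dimension over ℂ, with equality outside finitely many characteristics.

**Lemma 5.1.** If 3 divides m, then dim Z¹(Π_m;ℂ_χ) ≤ 3.

*Proof.* Over 𝔽₃ = ℤ[ω]/(1−ω), a cocycle is a homomorphism to 𝔽₃. Its values on the three families of lines are functions η₁, η₂, η₃: ℤ/m → 𝔽₃. The triple points give η₁(i)+η₂(j)+η₃(k) = 0 whenever i+j+k = 0. So the three functions are affine with a common slope, and their constant terms sum to zero. ∎

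Let e be the vanishing cycle of 𝓒₉⁺ at the vertex [0:0:1]. It bounds a disc P_e with nine holes. Let P̄_e be obtained from P_e by capping e. An identification of P_e with the page of 𝓒₃⁺, taking e to δ₀, gives two subspaces of Z¹(π₁P̄_e;ℂ_χ):

- L, the image of Z¹(Π₉;ℂ_χ) under restriction;
- V, the space Z¹(Π₃;ℂ_χ).

**Lemma 5.2.** The identification can be chosen so that dim(L+V) ≤ 4 and L∩V contains a ℤ[ω]-valued cocycle ξ with the following property. Modulo 1−ω, it takes each of the values 0, 1, 2 on three of the nine holes.

*Proof.* The space Z¹(Δ₃;ℂ_χ) consists of the triples with u₁+ωu₂+ω²u₃ = 0. It is spanned by a coboundary and by ξ₀ = (0,1,−ω²). The affine action ξ₀ has infinite image.

The surface P̄_e is the exceptional curve over the vertex, with nine discs removed. In the coordinate s = x/y, the map g on this curve is s ↦ s⁹, with marked values 0, 1, ∞. Factor it as s ↦ s³ ↦ s⁹.

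Give the three marked values order three. Then the second map is an orbifold covering. Its source has three cone points of order three, at the cube roots of unity, so its group is again Δ₃. The restriction of ξ₀ to this subgroup of finite index has infinite image, and so is not a coboundary. Using g_* and the quotient Δ₉ → Δ₃, we see that L contains the whole pullback of Z¹(Δ₃;ℂ_χ) under s ↦ s³.

Similarly, V contains the pullback of Z¹(Δ₃;ℂ_χ) under the restriction of f to a general line, which also has degree three. By Lemma 2.1, the two homomorphisms to Δ₃ agree under a suitable identification of the holed spheres.

Then dim(L∩V) ≥ 2, and Lemma 5.1 gives dim(L+V) ≤ 4. Take ξ to be the pullback of ξ₀. ∎

Fix this identification. Let c ⊂ P_e enclose a set S of three holes, and put τ = t_c. In a suitable geometric basis, τ conjugates three basis elements by their product c and fixes the others. A cocycle ζ sends c to a translation by ζ(c). Up to a fixed choice of sign for k, we therefore have

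$$\zeta\circ\tau^k=\zeta+k(1-\omega)\,\zeta(c)\,v, \tag{6}$$

where the cocycle v has value 1 on those three basis elements and 0 on the others. Modulo 1−ω, the cocycle v is the indicator function of S, and ξ(c) is the sum of the values of ξ on S.

Choose two holes on which ξ has the same reduction. Complete them to a set S by adding one of the six holes with a different reduction. For all six choices ξ(c) ≠ 0. The six cocycles v are linearly independent, because their reductions are. By Lemma 5.2 we can thus choose c with

$$\xi(c)\ne0,\qquad v\notin L+V. \tag{7}$$

### 5.2. The fillings

Replace the curve e in 𝓒₉⁺ by the twelve curves of τᵏ𝓒₃⁺. The product of their twists is t_e times the cubes of the twists about the nine holes of P_e. We obtain a relator 𝓕_k of type (1, 12⁹, 9¹⁸). So W(𝓕_k) fills the link in Theorem B. Let G_k be its fundamental group.

Let 𝕜 have characteristic different from three. An affine map with linear part ω has order three. By (1), applied to 𝓕_k and to τᵏ𝓒₃⁺, every affine action of G_k with linear part χ kills δ₀ and e. Consequently

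$$\mathcal Z_k(\Bbbk):=Z^1(G_k;\Bbbk_\chi)=\{\zeta\in Z^1(\Pi_9;\Bbbk_\chi):\ \zeta|_{\bar P_e}\circ\tau^k\in Z^1(\Pi_3;\Bbbk_\chi)\}.$$

For k ≠ 0, equations (6) and (7) show that

$$\mathcal Z_k(\mathbb C)=\{\zeta\in\mathcal Z_0(\mathbb C):\zeta(c)=0\},$$

and that this subspace has codimension one. Now let p ≠ 3 be prime, and let 𝕜 have characteristic p. By (6), 𝒵_p(𝕜) = 𝒵₀(𝕜). Hence

$$\dim\mathcal Z_p(\Bbbk)\ \ge\ \dim\mathcal Z_0(\mathbb C)\ >\ \dim\mathcal Z_p(\mathbb C).$$

A finitely presented group has finitely many characters of order three. For each of them, the dimension of Z¹ jumps in only finitely many characteristics. So each isomorphism type occurs only finitely often among the groups G_p. This proves the assertion about fillings.

### 5.3. The arrangements

Fill the 27 holes other than δ₀ with marked discs. Then 𝓕_k becomes a factorization of the full twist in B₂₇ into 93 full twists on three strands and two full twists on nine strands.

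A factorization of the full twist into conjugates of algebraic braids is the braid monodromy of a symplectic curve in ℂP² with the corresponding singularities [KK]. Let 𝒜_k be such a curve. All factors are pure braids, so its components are 27 symplectic lines. Their incidences do not depend on k, because τ is pure.

By the Zariski–van Kampen theorem, π₁(ℂP²∖𝒜_k) is the quotient of the group of the 27-punctured sphere in which each vanishing cycle commutes with the loops it encloses. An affine action with linear part χ sends each vanishing cycle to a translation. A translation commutes with a map of linear part ω only if it is trivial.

So the cocycle spaces of this group are again the spaces 𝒵_k(𝕜). The argument of §5.2 applies and completes the proof of Theorem B. ∎

## 6. Proof of Theorem C

### 6.1. Imposing relations

Let P be the page of 𝓒_m. Now let e be the vanishing cycle of a triple point o, bounding a disc P_e with three holes. The map f has degree one on the exceptional curve over o, and degree m−1 on the other component of the singular fiber.

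Applying Lemma 2.1 to both components gives a geometric basis x₁,…,x_{3m} with e = x₁x₂x₃, which f_* sends to (a,b,c,…,a,b,c). Let ϱ be the rotation xⱼ ↦ xⱼ₊₁, and put

$$\mathcal B=\mathcal C_m\cdot\varrho\mathcal C_m\cdots\varrho^{3m-1}\mathcal C_m .$$

The cyclic permutation of a, b, c is an automorphism of Δ_m, so f_* kills every curve of 𝓑. These curves include xⱼxⱼ₊₁xⱼ₊₂ for all j, which forces xⱼ₊₃ = xⱼ. Together with (5), this gives

$$\pi_1W(\mathcal B)=\Delta_m .$$

Put Q = π₁(P_e)/⟨⟨e⟩⟩ = ⟨a,b,c | abc⟩. The pure braid group of P_e is Q×⟨t_e⟩, by the Birman exact sequence. Choose the splitting u ↦ γ_u so that γ_u acts on Q as conjugation by u.

**Lemma 6.1.** For r₁,…,r_s ∈ Q, the fundamental group of W(𝓑·γ_{r₁}𝓑⋯γ_{r_s}𝓑) is the largest quotient of Δ_m in which all the rᵢ are central.

*Proof.* The kernel of π₁(P) → Δ_m is normally generated by e, the elements xⱼ⁻¹xⱼ₊₃, and the elements xⱼᵐ. Modulo e, the map γ_r conjugates x₁, x₂, x₃ by r and fixes the other generators. So the block γ_r𝓑 imposes exactly the relations [r,a] = [r,b] = [r,c] = 1. ∎

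### 6.2. Producing Hurwitz equivalences

For a relator 𝓕 on P, let Mon(𝓕) be the group generated by its twists in the mapping class group of the punctured sphere.

**Lemma 6.2.** For every u ∈ Q, the group Mon(𝓒_m) contains an element γ_uγ′ with γ′ supported outside P_e.

*Proof.* Let U be the space of lines in ℙ² that avoid all multiple points of the arrangement. By Zariski's hyperplane section theorem, π₁(U) is generated by loops in the general pencil through O. So Mon(𝓒_m) is the whole monodromy group of the family of 3m-pointed lines over U.

Take affine coordinates centered at o, in which the three lines through o are y = λᵢx. Let λ(s) be a loop of slopes, starting at the direction of O, that avoids the directions of all other multiple points. Every element of Q is represented by such a loop. For small ε > 0, the lines y = λ(s)x+ε form a loop in U.

On these lines, three marked points lie inside the circle |x| = √ε and all the others lie outside. So the monodromy preserves e. On the inside, use the coordinate y/x = λ(s)+ε/x. The three marked points stay at the λᵢ, while the collapsed outside moves along λ(s). The inside monodromy is therefore the corresponding point push, up to a power of t_e. ∎

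**Lemma 6.3.** Put 𝓕 = 𝓑·γ_{r₁}𝓑⋯γ_{r_s}𝓑. If w lies in the normal closure of r₁,…,r_s in Q, then 𝓕·γ_{[w,b]}𝓑 is Hurwitz equivalent to 𝓕·𝓑.

*Proof.* Let J = {u ∈ Q : γ_u ∈ Mon(𝓕)}. Conjugating by the elements μ = γ_uγ′ of Lemma 6.2 shows that J is normal in Q.

For r = rᵢ, both μ and γ_rμγ_r⁻¹ lie in Mon(𝓕). Hence so does γ_rμγ_r⁻¹μ⁻¹ = γ_{[r,u]}. Thus every rᵢ is central in Q/J. Then w is also central in Q/J, and [w,b] ∈ J.

It remains to see that the last block can be conjugated by any element of Mon(𝓕) using Hurwitz moves. The product of the twists in the block is central. So a curve c of 𝓕 can be moved across the block without changing either of them. Moving the block back across c instead applies t_c^{±1} to the block and leaves c unchanged. These operations give the required equivalence. ∎

### 6.3. A suitable group

Fix disjoint recursively enumerable sets A₀, A₁ ⊂ ℕ that cannot be separated by a recursive set.

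**Lemma 6.4.** There is a nontrivial, perfect, finitely presented group Γ generated by involutions s₁,…,s_g, with the following properties. It is normally generated by one element t. It has a computable sequence of words wⱼ such that wⱼ = 1 for j ∈ A₀ and wⱼ = t for j ∈ A₁.

*Proof.* Take the elementary abelian 2-group generated by t and the wⱼ, subject to the stated relations. It is recursively presented, and t ≠ 1 in it. By the Higman–Neumann–Neumann and Higman embedding theorems, it embeds in a finitely presented group H, with computable images of the generators. Next embed H in a finitely generated nonabelian simple group S. These three theorems are in [LS, Chapter IV].

The group S is generated by finitely many conjugates s₁,…,s_g of the involution t. Write the generators of H as words in the sᵢ. Define Γ by the generators sᵢ and the following finitely many relations, all valid in S:

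- the relations sᵢ² = 1 and the defining relations of H;
- an expression of each sᵢ as a conjugate of t;
- an expression of each sᵢ as a product of commutators.

Then Γ surjects onto S and has the required properties. ∎

**Lemma 6.5.** For m = 2^{2g+2}, there is a surjection Δ_m → G := Γ ≀ ℤ/m that sends b to the shift.

*Proof.* We use the sparse-support trick of B. H. and H. Neumann. Let α ∈ Γ^{ℤ/m} have entries s₁,s₁,s₂,s₂,…,s_g,s_g at the positions 2,4,8,…,2^{2g}, and trivial entries elsewhere. Let σ be the shift.

Then α² = σᵐ = 1. Also (ασ)ᵐ = 1, since every cyclic product of the entries of α is trivial. So a ↦ α, b ↦ σ defines a homomorphism.

The nonzero differences of the chosen positions are distinct modulo m. Thus two different shifts of α, each nontrivial at coordinate 0, have supports meeting only there. Their commutators give all the elements [sᵢ,sⱼ] at coordinate 0. Conjugating by shifts of α gives all of [Γ,Γ] = Γ at that coordinate. Together with σ, this generates G. ∎

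### 6.4. Conclusion

The group G is finitely presented, so G = Q/⟨⟨r₁,…,r_s⟩⟩ for some rᵢ. Place Γ at coordinate 0 of G, and rewrite the wⱼ as words in Q. Define

$$\mathcal F=\mathcal B\cdot\gamma_{r_1}\mathcal B\cdots\gamma_{r_s}\mathcal B,\qquad W=W(\mathcal F\cdot\mathcal B),\qquad W_j=W(\mathcal F\cdot\gamma_{[w_j,b]}\mathcal B).$$

These are Stein fillings of Y(−n; (d,d−1)ⁿ), with n = 3m and d = 3m²(s+2). The factorization defining Wⱼ is computable from j. By Lemma 6.1, π₁W surjects onto G, so it is nonabelian.

If j ∈ A₀, then wⱼ = 1 in G. By Lemma 6.3, Wⱼ is Stein deformation equivalent to W.

If j ∈ A₁, then by Lemma 6.1 the group π₁Wⱼ is a central extension of G/⟨⟨[t,σ]⟩⟩. In that quotient, the copies of t in two adjacent coordinates are equal. So t is central in the image of Γ. Since Γ is perfect and normally generated by t, its image is trivial, and the quotient is cyclic. A central extension of a cyclic group is abelian. Hence Wⱼ is not homotopy equivalent to W.

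An algorithm for any of the four equivalence relations in Theorem C would therefore separate A₀ from A₁. This is impossible, and Theorem C follows. ∎
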